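\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the Fine Distribution of Fluctuations of Zeta Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
The Gaussian law for the displacement of a zeta zero with index near $N$ is proved with error $O(e^{-\xi^2/2}/\sqrt{\log\log N})$ at the point $\xi$. This gives a Berry--Esseen bound, a local limit theorem, and Gaussian tails for all $\xi=o(\sqrt{\log\log N})$. The same precision is obtained for two zeros, however close their indices are. As a consequence, the proportion of zeros that obey Gram's law has exact order $1/\sqrt{\log\log N}$, and the number of sign changes of $S(t)$ in $[T,2T]$ has exact order $T\log T/\sqrt{\log\log T}$.
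\end{quotation}

\section{Introduction}

The subject of this paper is the accuracy of the Gaussian approximation for zeros of the Riemann zeta function. Selberg \cite{S44,S46} found that the remainder in the zero counting formula has Gaussian moments. Kargin \cite{Kargin}, guided by Gustavsson's theorem on random matrices \cite{Gus}, and Korolev \cite{Kor1,Kor2} proved a Gaussian law for the position of an individual zero. A typical displacement is about $\sqrt{\log\log N}$ mean spacings. We follow its distribution down to the scale of one spacing, and far into the tails.

Let $0<\gamma_1\le\gamma_2\le\dots$ be the ordinates of all zeros in the upper half-plane, listed with multiplicity, and let $\mathcal N(t)$ be their counting function. If $t$ is not an ordinate, then
\[
\mathcal N(t)=g(t)+S(t),\qquad g(t):=\frac{\vartheta(t)}{\pi}+1=\frac t{2\pi}\log\frac t{2\pi e}+\frac78+O\Big(\frac1t\Big),
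\]
where $\vartheta$ is the Riemann--Siegel function and $S(t)=\pi^{-1}\arg\zeta(\frac12+it)=O(\log t)$. As in \cite{Kargin}, define $t_k$ and $f_k$ by
\[
\frac{t_k}{2\pi}\log\frac{t_k}{2\pi e}+\frac78=k-\frac12,\qquad
f_k=\frac{(\gamma_k-t_k)\log t_k}{\sqrt{2\log\log t_k}}.
\]

Call $\theta\in(0,1]$ \emph{admissible} if $\theta>93/283$ or if the Riemann hypothesis (RH) is true. A proof of RH with a formal verification was announced in November 2026 (see \cite{RH}). Granting it, everything below holds for every $\theta>0$. For $\theta>93/283$ we make no use of it.

Fix an admissible $\theta$. Let $M$ be an integer with $\lfloor N^\theta\rfloor\le M\le2N$, and let $\PP_N$ and $\E_N$ refer to an integer $k$ chosen uniformly from $[N,N+M)$. Put $L=\log\log N$, and let $Y$ be a standard Gaussian variable. In the following theorems $N$ is large, and $c>0$ and the implied constants depend only on $\theta$ unless a subscript says otherwise.

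\begin{theorem}\label{main}
(i) Uniformly for $|\xi|\le c\sqrt L$,
\begin{equation}\label{eq:main}
\PP_N\{f_k>\xi\}=\PP\{Y>\xi\}+O\bigg(\frac{e^{-\xi^2/2}}{\sqrt L}\bigg).
\end{equation}
(ii) For every integer $p\ge0$, $\E_Nf_k^p=\E Y^p+O_p(L^{-1/2})$.\newline
(iii) Formula (\ref{eq:main}) also holds for $\pi S(t)\sqrt{2/L}$ in place of $f_k$, where $t$ is uniform in $[T,T+H]$, $T^\theta\le H\le T$, and $L=\log\log T$.
\end{theorem}

Three consequences are immediate. The Kolmogorov distance between $f_k$ and $Y$ is $O(L^{-1/2})$. For $0\le\xi\le c\sqrt L$,
\[
\PP_N\{\pm f_k>\xi\}=\PP\{Y>\xi\}\Big(1+O\Big(\frac{1+\xi}{\sqrt L}\Big)\Big).
\]
Finally, $\PP_N\{a<f_k\le b\}\sim\PP\{a<Y\le b\}$ if $a,b=o(\sqrt L)$ and $(b-a)\sqrt L\to\infty$. The last condition says only that the interval covers a growing number of mean spacings.

The main theorem of \cite{Kargin} gives convergence for fixed $\xi$ and $p$, without a rate, when $\theta>1/2$. Korolev's results cover $\theta>27/82$, which is the range of Karatsuba's density theorem \cite{Kar}; our exponent $93/283$ is slightly smaller. Under RH, Selberg \cite{S44} already treated the moments of $S(t)$ for all $\theta>0$. The main novelty is therefore the error term in (\ref{eq:main}), which to our knowledge is new even for $\theta=1$ and under RH. The best earlier rate for $S(t)$ that we know is $O(\log L/\sqrt L)$, due to Selberg and Tsang \cite{S92,Tsang}; see \cite{HW} for recent work on rates. Radziwi\l\l\ \cite{Rad} obtained Gaussian tails for $\log|\zeta|$ when $\xi\ll L^{1/10-\eps}$, and noted that under RH his method reaches $L^{1/6-\eps}$ for $S(t)$. Inoue \cite{Inoue} reached the exponent $1/6$ for $\log|\zeta|$. Radziwi\l\l\ conjectured that the true range for $\log|\zeta|$ is $o(\sqrt L)$, and part (iii) proves the analogue of this conjecture for $S(t)$. For $\xi\asymp\sqrt L$, the order of magnitude of the upper tail of $\log|\zeta|$ is studied in \cite{AB,AC}.

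Next we consider two zeros.

\begin{theorem}\label{main2}
Fix $B>0$. Let $d=(\log N)^\beta$ be an integer, where $0\le\beta\le B$, and let $(Y_1,Y_2)$ be a centered Gaussian vector with unit variances and correlation $(1-\beta)_+$. Uniformly in $d$ and in $|\xi_1|,|\xi_2|\le c\sqrt L$,
\[
\PP_N\{f_k>\xi_1,\ f_{k+d}>\xi_2\}=\PP\{Y_1>\xi_1,\ Y_2>\xi_2\}+O_B\bigg(\frac{e^{-\xi_1^2/2}+e^{-\xi_2^2/2}}{\sqrt L}\bigg).
\]
\end{theorem}

The limit for fixed $\beta>0$ and $\theta=1$ is the second theorem of \cite{Kargin}; the same correlation was found for $\log\zeta$ by Bourgade \cite{Bourgade}. Kargin asked about shorter distances, and our error term is small enough to give information there. For example, if $d\to\infty$ arbitrarily slowly and $\log d=o(L)$, then
\[
\PP_N\{f_kf_{k+d}<0\}\sim\frac1\pi\sqrt{\frac{2\log d}L}.
\]

At the scale of one spacing we find the order of magnitude. Let $D_k=g(\gamma_k)-k$. The integer $\Delta_k=\lceil D_k\rceil$ is the signed number of Gram intervals by which $\gamma_k$ is displaced, and $\gamma_k$ obeys Gram's law if $\Delta_k=0$ (see \cite{Kor1}).

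\begin{theorem}\label{main3}
(i) Uniformly for real $|v|\le cL$,
\[
\PP_N\{v-1<D_k\le v\}\asymp L^{-1/2}e^{-\pi^2v^2/L}.
\]
In particular, $\PP_N\{\Delta_k=0\}\asymp L^{-1/2}$.\newline
(ii) If $T$ is large and $T^\theta\le H\le T$, then the number of sign changes of $S(t)$ in $[T,T+H]$ is $\asymp H\log T/\sqrt{\log\log T}$.
\end{theorem}

Sign changes were studied by Selberg \cite{S46,S92}, Ghosh \cite{Ghosh} and Tsang \cite{Tsang}. Selberg conjectured that their number up to height $T$ is asymptotic to $T\log T/\sqrt{\pi\log\log T}$. The best earlier bounds known to us miss this order by a factor $\exp(O((\log\log\log T)^2))$ from below and by a factor $\log\log\log T$ from above.

Our proof of (\ref{eq:main}) applies without change to $\pi\Delta_k\sqrt{2/L}$. By Theorem \ref{main3}(i), this variable has atoms as large as the error term, so for it the error term is best possible.

Several ingredients are borrowed. Splitting the primes into blocks, truncating an exponential on each block, and stopping at the first bad block is the method of Harper \cite{Harper} and of Radziwi\l\l\ and Soundararajan \cite{RS}. Majorants of indicators by squares of Dirichlet polynomials, combined with twisted moments, are used in \cite{ABR,AB}. Zeros off the line are detected by a mollifier, following \cite{S46,Kar}. The new step is to approximate the indicator of $\{S(t)>v\}$ by one short polynomial, with an error that is localized near the level $v$ at every scale.

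Section \ref{s:outline} reduces Theorem \ref{main} to two propositions. Section \ref{s:trunc} constructs the polynomial, and Section \ref{s:moments} computes its moments. Section \ref{s:exp} deals with zeros off the line. Section \ref{s:selberg} completes the proof of Theorem \ref{main}. Sections \ref{s:cov} and \ref{s:sign} prove Theorems \ref{main2} and \ref{main3}, and Section \ref{s:concl} lists what remains open.

\section{Outline of Proofs}\label{s:outline}

Any admissible exponent can be decreased to an admissible exponent below $1/3$. So fix an admissible $\theta<1/3$ which is strictly smaller than the exponent in the Introduction. We shall choose a small $\eps\le\theta/13$, then a large integer $j_0$ and a small $\lambda_0\le1/2$, all depending only on $\theta$. The parameter $T$ is large, and $C$ denotes a constant that may change from line to line.

A \emph{window} is an interval $\I\subset[T/2,2T]$ of length $H\in[T^\theta,T^{1/3}]$. The symbols $\PP_\I$ and $\E_\I$ refer to a uniform point $t\in\I$. Let $V$ be any number with $|2\pi^2V-\log\log T|\le1$, and define
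\[
\Gamma(h)=\frac1{2\pi^2}\sum_{p\le T}\frac{\cos(h\log p)}p,\qquad
\omega(v)=V^{-1/2}\min_{|\lambda|\le\lambda_0}e^{\lambda^2V/2-\lambda v}.
\]
The function $\omega$ is even and dominates the centered Gaussian density of variance $V$. It equals $V^{-1/2}e^{-v^2/2V}$ for $|v|\le\lambda_0V$, and
\begin{equation}\label{eq:omega}
\omega(v+u)\le e^{\lambda_0|u|}\omega(v).
\end{equation}

All our results come from the following one.

\begin{theorem}\label{thmS}
Let $\I$ and $\I+h$ be windows. Let $(G_1,G_2)$ be a centered Gaussian vector, possibly degenerate, with variances $V$ and covariance $\Gamma(h)+O(1)$. Then, uniformly in $h$ and in real $v_1,v_2$,
\[
\PP_\I\{S(t)>v_1,\ S(t+h)>v_2\}=\PP\{G_1>v_1,\ G_2>v_2\}+O\big(\omega(v_1)+\omega(v_2)+T^{-\eps}\big).
\]
\end{theorem}

The case $h=0$, $v_1=v_2$, $G_1=G_2$ gives the distribution of $S(t)$ alone. By subtraction, the theorem remains true if either inequality is reversed on both sides. (The distribution of $S$ has no atoms, since $S$ is strictly decreasing between ordinates.)

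In Section \ref{s:trunc} we define real trigonometric polynomials $\A_v(t)$, the same for all windows, with two properties.

\begin{proposition}\label{propA}
For every window $\I$, every real $v$ and $a\in\{1,2\}$,
\[
\E_\I\big|\A_v(t)-\one\{S(t)>v\}\big|^a\ll\omega(v).
\]
\end{proposition}

\begin{proposition}\label{propB}
Under the assumptions of Theorem \ref{thmS},
\[
\E_\I\A_{v_1}(t)\A_{v_2}(t+h)=\PP\{G_1>v_1,\ G_2>v_2\}+O\big(\omega(v_1)+\omega(v_2)+T^{-\eps}\big).
\]
\end{proposition}

\textbf{Proof of Theorem \ref{thmS}:} Let $e_1,e_2$ be the differences between $\A_{v_1}(t)$, $\A_{v_2}(t+h)$ and the corresponding indicators. The product of the polynomials differs from the product of the indicators by at most $|e_1|+|e_2|+e_1^2+e_2^2$. Now apply the two propositions. $\square$

\medskip
\textbf{Proof of Theorem \ref{main}:} Put $V=L/2\pi^2$ and $v=\xi\sqrt V$. If $c$ is small and $|\xi|\le c\sqrt L$, then $\omega(v)=V^{-1/2}e^{-\xi^2/2}\ge T^{-\eps}$. So part (iii) follows by cutting $[T,T+H]$ into windows.

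For the other parts, note that $D_k=O(\log N)$. The mean value theorem gives $D_k=f_k\sqrt V(1+O(1/\log N))+O(1)$, and hence
\begin{equation}\label{eq:Df}
D_k=f_k\sqrt V+O(1).
\end{equation}
Cut $[N,N+M)$ into runs $[K,K')$ of between $N^\theta\log N$ and $3N^\theta\log N$ integers. It suffices to treat one run. Define $\I=[T,T+H]$ by $g(\I)=[K,K']$. This is a window, and $\log\log T=L+o(1)$. Within distance $2H$ of $T$ we have $g'=\nu(1+O(T^{-2/3}))$, where $\nu=g'(T)\sim(\log T)/2\pi$. Thus, if $t$ is uniform in $\I$, then $k=\lfloor g(t)\rfloor$ is uniform in the run, up to $O(T^{-2/3})$ in total variation.

If $t'$ is not an ordinate, then $\gamma_n>t'$ exactly when $\mathcal N(t')<n$. In other words,
\[
D_n>g(t')-n\iff-S(t')>g(t')-n.
\]
Let $d\ge0$ be an integer, suppose that $d+|v|\le(\log N)^{O(1)}$, and put $t^\pm=t+(d+v\pm C_0)/\nu$, where $C_0$ is a large constant. Then $g(t^\pm)-(k+d)$ is within $2$ of $v\pm C_0$. By (\ref{eq:Df}), for almost all $t$,
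\begin{equation}\label{eq:sandwich}
S(t^+)<-v-2C_0\ \Longrightarrow\ f_{k+d}>\xi\ \Longrightarrow\ S(t^-)<-v+2C_0.
\end{equation}
Take $d=0$. Theorem \ref{thmS} and (\ref{eq:omega}) show that, for $|v|\le\log^2N$, the proportion of the run with $f_k>\xi$ is
\[
\PP\{Y>\xi\}+O(\omega(v)+T^{-\eps}).
\]
This proves (i). For (ii), integrate this formula against $p\xi^{p-1}$, using $f_k\sqrt V=O(\log N)$ and $\omega(v)\ll V^{-1/2}e^{-|\xi|}$. The last bound comes from the choice $\lambda=\pm V^{-1/2}$. $\square$

\section{Truncated Exponentials}\label{s:trunc}

Let $X_p$ be variables on the unit circle, indexed by primes, and extend them completely multiplicatively to $X_n$. A \emph{polynomial of length at most $\ell$} is a sum $A=\sum a_{m,n}X_m\overline{X_n}$ over coprime $m,n$ with $mn\le\ell$. We regard it as a function of $t$ by putting $X_p=p^{-it}$. We also regard it as a random variable, with expectation $\E$, by taking the $X_p$ independent and uniform. Replacing each $X_p$ by $X_pp^{-ih}$ gives a polynomial $A^{[h]}$, and $A^{[h]}(t)=A(t+h)$.

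Put $\|A\|=\sum|a_{m,n}|$. Then $\|A\|^2\le\ell^2\E|A|^2$, and distinct frequencies $\log(m/n)$ are $\gg\ell^{-2}$ apart. Since $13\eps\le\theta$, termwise integration shows that for $A_1,A_2$ of length at most $T^{3\eps}$,
\begin{equation}\label{eq:mean}
\E_\I A_1\overline{A_2}=\E A_1\overline{A_2}+O\Big(T^{-\eps}\big(\E|A_1|^2\,\E|A_2|^2\big)^{1/2}\Big).
\end{equation}

For $j\ge j_0$ put
\[
r_j=e^j,\qquad b_j=r_j^{3/5},\qquad k_j=\lfloor r_j^{9/10}\rfloor,\qquad q_j=\exp(r_j^{19/20}).
\]
Let $J$ be the least integer with $T^{1/r_J}<8$, so that $r_J\asymp\log T$. Set $y_j=T^{1/r_j}$ for $j<J$ and $y_J=1$. Define
\[
s_p=\frac{\Im X_p}{\pi\sqrt p},\qquad P_j=\sum_{y_{j+1}<p\le y_j}s_p,\qquad S_j=\sum_{p\le y_j}s_p.
\]
By Mertens' theorem, $\sum1/p\ll1$ over each block $(y_{j+1},y_j]$, and
\[
V_j:=\E S_j^2=V-\frac j{2\pi^2}+O(1)\qquad(j_0\le j\le J).
\]

Let $E_k(z)=\sum_{n\le k}z^n/n!$. Comparing Taylor coefficients, we get
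\begin{equation}\label{eq:taylor}
|E_k(z_1)E_k(z_2)-e^{z_1+z_2}|\le\sum_{n>k}\frac{(|z_1|+|z_2|)^n}{n!}\le e^{3|z_1|+3|z_2|-k}.
\end{equation}
For $j_0\le j\le J$ and real $v,w$, define
\[
\Pi_j(z)=\prod_{j\le l<J}E_{k_l}(zP_l),\qquad\Omega_j=\prod_{j_0\le l<j}(1+P_l^2)^{k_l},
\]
\[
\A_v=\frac1{2\pi i}\int_{(1)}\Pi_{j_0}(z)e^{-vz-z^4}\frac{dz}z,\qquad
\B_{j,w}=\frac1{2\pi i}\int_{(0)}\Pi_j(z)e^{-wz-z^4}\,dz.
\]
Here $(a)$ is the line $\Re z=a$. Both $\A_v$ and $\B_{j,w}$ are real polynomials in the $P_l$. Also,
\[
\Omega_j\B_{j,w}^2=|A_{j,w}|^2,\qquad\text{where}\quad A_{j,w}=\B_{j,w}\prod_{j_0\le l<j}(1+iP_l)^{k_l}.
\]
We take $j_0$ so large that $\sum_{l\ge j_0}k_l/r_l\le\eps$. Then $\A_v$ and $A_{j,w}$ have length at most $T^\eps$.

\begin{lemma}\label{pointwise}
Let $j_0$ be large and $j_0\le j\le J$. Suppose that $|P_l|\le b_l$ for $j\le l<J$. Then\newline
(i) $|\A_v-\one\{S_j>v\}|\ll(q_j\Omega_j)^{1/2}e^{-|S_j-v|}$, and\newline
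(ii) $\B_{j,w}\gg1$ if $|S_j-w|\le1$.
\end{lemma}

\textbf{Proof:} Write $\Pi_j(z)=e^{zS_j}R(z)$. The function $R$ is entire and $R(0)=1$. By (\ref{eq:taylor}),
\begin{equation}\label{eq:R}
|R(z)-1|\le\prod_{l\ge j_0}\big(1+e^{4|z|b_l-k_l}\big)-1.
\end{equation}
The factors with $8|z|b_l\le k_l$ have a bounded product. For the others $r_l^{3/10}\ll|z|$, so $b_l\ll|z|^2$. Since the $b_l$ grow geometrically, the right side of (\ref{eq:R}) is at most $\exp(C(1+|z|)^3)$, with an absolute $C$.

For (i), write
\[
\A_v=\frac1{2\pi i}\int_{(1)}e^{z(S_j-v)}R(z)\prod_{j_0\le l<j}E_{k_l}(zP_l)\,e^{-z^4}\frac{dz}z.
\]
If $S_j>v$, move the line to $(-1)$; the residue at $0$ is $1$. Otherwise leave the line in place. We have
\[
|E_k(zP)|\le(1+|zP|)^k\le(1+|z|^2)^{k/2}(1+P^2)^{k/2}.
\]
With $K=\sum_{j_0\le l<j}k_l\ll r_j^{9/10}$, the remaining integral is therefore
\[
\ll e^{-|S_j-v|}\Omega_j^{1/2}\int(2+\tau^2)^{K/2}e^{-\tau^4/2}\,d\tau\ll e^{-|S_j-v|}\Omega_j^{1/2}\exp(Cjr_j^{9/10}).
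\]
The last factor is $O(q_j^{1/2})$.

For (ii), the right side of (\ref{eq:R}) tends to $0$ for each $z$ as $j_0\to\infty$. By dominated convergence,
\[
\B_{j,w}=\frac1{2\pi}\int\cos(\tau(S_j-w))e^{-\tau^4}\,d\tau+o(1)
\]
as $j_0\to\infty$, uniformly in all other parameters. The integral is at least $\int(1-\tau^2/2)e^{-\tau^4}d\tau>0$. $\square$

\section{Moments of the Approximation}\label{s:moments}

By a \emph{weight of size $\Sigma$} we mean a random variable $W=\exp\sum_pu_p(X_p)$, where the $u_p$ are real and
\[
\E u_p=0,\qquad|u_p|\le\frac{\eta_p}{\sqrt p},\qquad\eta_p\ll1,\qquad\sum_p\frac{\eta_p}p\le\Sigma<\infty.
\]
The series $\sum u_p$ converges almost surely. Let $W_j=\exp\sum_{p\le y_j}u_p$. We shall use Hoeffding's inequality $\E e^U\le e^{a^2/2}$ for real centered $U$ with $|U|\le a$. It implies that $\E P_l^{2n}\le(Cn)^n$.

\begin{lemma}\label{laplace}
Let $W$ be a weight of size $\Sigma$. Let $|\Re z_1|,|\Re z_2|\le1$ and $Z=1+|z_1|+|z_2|$. Uniformly in $j$ and in real $h$,
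\[
\big|\E\,W_j\Pi_j(z_1)\Pi_j^{[h]}(z_2)\big|\le\exp\Big(\tfrac12\Re\E\big(z_1S_j+z_2S_j^{[h]}\big)^2+C\Sigma+CZ^3\Big).
\]
\end{lemma}

\textbf{Proof:} Put $a_p=z_1s_p+z_2s_p^{[h]}$. We claim that
\begin{equation}\label{eq:oneprime}
|\E e^{u_p+a_p}|\le\exp\Big(\tfrac12\Re\E a_p^2+C\eta_pp^{-1}+CZ^3p^{-3/2}\Big).
\end{equation}
If $Z/\sqrt p$ is below a small constant, Taylor's formula gives
\[
\log\E e^{u_p+a_p}=\tfrac12\E(u_p+a_p)^2+O(Z^3p^{-3/2}).
\]
Since $u_p$ is real and $\Re a_p\ll p^{-1/2}$, the terms containing $u_p$ contribute $O(\eta_p/p)$ to the real part. This proves the claim for such $p$. For the other primes the left side of (\ref{eq:oneprime}) is at most $\exp(CZ/\sqrt p)$, and both $Z/\sqrt p$ and $|\E a_p^2|$ are $O(Z^3p^{-3/2})$. So the claim holds for them too.

The expectation in the lemma is a product over the blocks. Let $M_l$ be the product of the right sides of (\ref{eq:oneprime}) over block $l$. Then $M_l\ge e^{-CZ^2}$. By (\ref{eq:taylor}), replacing the two truncated exponentials in this block by true exponentials changes its expectation by at most
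\[
e^{-k_l}\,\E\exp\Big(\sum_{y_{l+1}<p\le y_l}u_p+3Z|P_l|+3Z|P_l^{[h]}|\Big)\le e^{CZ^2-k_l}.
\]
Here we applied Hoeffding's inequality to each of the four choices of signs. So block $l$ contributes at most $M_l(1+e^{CZ^2-k_l})$. Only $O(\log2Z)$ indices have $k_l\le2CZ^2$, and therefore $\prod_l(1+e^{CZ^2-k_l})\le\exp(O(Z^3))$. $\square$

\begin{lemma}\label{local}
Let $W$ be a weight of size $\Sigma$. For $j_0\le j\le J$ and real $w$,
\[
\E\,W|A_{j,w}|^2\ll e^{C\Sigma}q_j\,\omega(w).
\]
If $j>j_0$ and $m\ge1$, then also $\E\,P_{j-1}^{2m}|A_{j,w}|^2\ll(Cm)^mq_j\,\omega(w)$, with an absolute $C$.
\end{lemma}

\textbf{Proof:} Let $|\lambda|\le\lambda_0$. Write $\B_{j,w}^2$ as a double integral over $z_a=\lambda/2+i\tau_a$, $a=1,2$. Lemma \ref{laplace} with $h=0$ gives
\begin{align*}
\E\,W_j\B_{j,w}^2&\ll e^{C\Sigma+\lambda^2V_j/2-\lambda w}\iint e^{-V_j(\tau_1+\tau_2)^2/2-(\tau_1^4+\tau_2^4)/2}\,d\tau_1d\tau_2\\
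&\ll e^{C\Sigma+\lambda^2V_j/2-\lambda w}(1+V_j)^{-1/2}.
\end{align*}
We have $V_j\le V+O(1)$ and $V\ll j(1+V_j)$. With the best $\lambda$, the bound becomes $O(e^{C\Sigma}j^{1/2}\omega(w))$.

The variables $W/W_j$, $\Omega_j$ and $P_{j-1}$ involve only primes $p>y_j$, so they are independent of $W_j\B_{j,w}^2$. They satisfy
\[
\E(W/W_j)^2\le e^{C\Sigma},\qquad\E\Omega_j^2\le\exp(Cjr_j^{9/10}),\qquad\E P_{j-1}^{4m}\le(Cm)^{2m}.
\]
Both assertions now follow from the Schwarz inequality. $\square$

\medskip
\textbf{Proof of Proposition \ref{propB}:} Define an entire function $F$ by
\[
e^{-z_1^4-z_2^4}\,\E\,\Pi_{j_0}(z_1)\Pi_{j_0}^{[h]}(z_2)=F(z_1,z_2)\,\E e^{z_1G_1+z_2G_2}.
\]
Then $F(0,0)=1$. The covariance matrices of $(S_{j_0},S_{j_0}^{[h]})$ and $(G_1,G_2)$ differ by $O(1)$, uniformly in $h$. By Lemma \ref{laplace} with $W=1$,
\[
F(z_1,z_2)\ll e^{-(\tau_1^4+\tau_2^4)/2}\qquad(|\Re z_a|\le1,\ \tau_a=\Im z_a).
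\]
Put
\[
\mathcal K(u_1,u_2)=\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}e^{u_1z_1+u_2z_2}F(z_1,z_2)\,dz_1dz_2.
\]
Moving each line to $(\pm1)$ shows that $\mathcal K\ll e^{-|u_1|-|u_2|}$, and Fourier inversion gives $\iint\mathcal K=1$. Since $e^{az}/z=\int_{-\infty}^ae^{uz}du$ for $\Re z=1$, Fubini's theorem yields
\[
\E\A_{v_1}\A_{v_2}^{[h]}=\iint\mathcal K(u_1,u_2)\,\PP\{G_1>v_1+u_1,\ G_2>v_2+u_2\}\,du_1du_2.
\]
By (\ref{eq:omega}), the probability differs from its value at $u_1=u_2=0$ by at most $\sum_a|u_a|e^{|u_a|/2}\omega(v_a)$. Hence
\[
\E\A_{v_1}\A_{v_2}^{[h]}=\PP\{G_1>v_1,\ G_2>v_2\}+O(\omega(v_1)+\omega(v_2)).
\]
In particular $\E\A_v^2\ll1$, and (\ref{eq:mean}) completes the proof. $\square$

\section{Exponential Sums and Zeros off the Line}\label{s:exp}

For $j_0\le j<J$ put $x_j=y_j^{1/3}\ge2$. Let $\mathcal Z_j$ be the set of $t$ for which there is a zero $\frac12+\delta+i\gamma$ with
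\begin{equation}\label{eq:Z}
\delta>\frac2{\log x_j},\qquad|t-\gamma|\le\frac{x_j^{3\delta}}{\log x_j}.
\end{equation}
We need the following weighted density estimate.

\begin{proposition}\label{density}
For every window $\I$, for $j_0<j\le J$ and for real $w$,
\[
\E_\I\,\one_{\mathcal Z_{j-1}}|A_{j,w}|^2\ll e^{-\eps r_j/4}q_j\,\omega(w).
\]
\end{proposition}

Under RH the sets $\mathcal Z_j$ are empty. So in this section we assume that $\theta>93/283$.

We use exponent pairs in the following form \cite[Chapter 3]{GK}. Let $(\kappa,\ell)$ be an exponent pair. Suppose that on a subinterval of $[R,2R]$ the first few derivatives of a real function $f(u)$ agree with those of $y/u$, up to a sufficiently small relative error. Then the sum of $e^{if(n)}$ over this subinterval is
\begin{equation}\label{eq:pair}
\ll(|y|/R^2)^\kappa R^\ell+R^2/|y|.
\end{equation}
Bourgain \cite{Bourgain} proved that $(13/84+\eps,55/84+\eps)$ is an exponent pair. Applying van der Corput's $A$-process twice and then the $B$-process, we obtain the pair $(76/207,110/207)+O(\eps)$.

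Write $\zeta_X(s)=\sum X_nn^{-s}=\prod(1-X_pp^{-s})^{-1}$. For $\Re s>1/2$, the sum and the product converge in $L^2$.

\begin{lemma}\label{twisted}
Let $\eps$ be small enough in terms of $\theta$. Let $\sigma=\frac12+\alpha$ with $1/\log T\le\alpha\le3/4$, and let $A_1,A_2$ have length at most $T^{2\eps}$. For every interval $\I\subset[T/3,3T]$ of length $H\in[T^\theta,T^{1/3}]$,
\[
\E_\I|\zeta(\sigma+it)A_1-A_2|^2\ll\E|\zeta_X(\sigma)A_1-A_2|^2+T^{-5\eps}(\|A_1\|+\|A_2\|)^2.
\]
\end{lemma}

\textbf{Proof:} Let $\I=[T_0,T_0+H]$ and $Q=T_0/2\pi$. Fix a smooth, compactly supported $\varphi\ge0$ which has integral $1$ and is positive on $[0,1]$. Write $\langle F\rangle=\int F(T_0+Hu)\varphi(u)\,du$. We shall show that for coprime $a,b$ with $ab\le T^{4\eps}$, up to errors $O(T^{-5\eps})$,
\begin{align}
\langle(a/b)^{-it}\rangle&=\one\{a=b\},\qquad\langle\zeta(\sigma+it)(a/b)^{-it}\rangle=\one\{a=1\}\,b^{-\sigma},\label{eq:first}\\
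\langle|\zeta(\sigma+it)|^2(a/b)^{-it}\rangle&=\frac{\zeta(1+2\alpha)}{(ab)^{1/2+\alpha}}+Q^{-2\alpha}\frac{\zeta(1-2\alpha)}{(ab)^{1/2-\alpha}}.\label{eq:second}
\end{align}

These formulas imply the lemma. Indeed, expand $\langle|\zeta A_1-A_2|^2\rangle$. All main terms except the last one in (\ref{eq:second}) add up to $\E|\zeta_X(\sigma)A_1-A_2|^2$. The last one is negligible if $\alpha\ge1/2$. If $\alpha<1/2$, then $\zeta(1-2\alpha)<0$. Moreover, $a/b\mapsto(ab)^{\alpha-1/2}$ is positive definite on the positive rationals, because it is a product over primes of Fourier coefficients of Poisson kernels. So this term makes a non-positive contribution.

The formulas (\ref{eq:first}) follow from the rapid decay of $\widehat\varphi(y)=\int\varphi(u)e^{-iuy}du$ and from $\zeta(\sigma+it)=\sum_{n\le T}n^{-\sigma-it}+O(T^{-1/2})$ \cite[Theorem 4.11]{Tit}.

To prove (\ref{eq:second}), let $t=T_0+O(H)$ and put
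\[
F(z)=Q^z\zeta(\tfrac12+z+it)\zeta(\tfrac12+z-it),\qquad\Phi(z)=\frac{2ze^{z^2-\alpha^2}}{z^2-\alpha^2}.
\]
The function $\Phi$ is odd and has residue $1$ at $\pm\alpha$. In $\frac1{2\pi i}\int_{(1)}F\Phi\,dz$, move the line to $(0)$. We collect $F(\alpha)=Q^\alpha|\zeta(\sigma+it)|^2$ and two negligible residues at $\frac12\pm it$. For $|\tau|\le\log T$, the functional equation gives
\[
F(i\tau)=Q^{2i\tau}e^{-2i(\vartheta(t+\tau)-\vartheta(t-\tau))}F(-i\tau)=\big(1+O(|\tau|H/T)\big)F(-i\tau).
\]
In this range $F(i\tau)\ll T^{1/2}$ and $\tau\Phi(i\tau)\ll e^{-\tau^2}$, and larger $\tau$ are negligible. Since $\Phi$ is odd, the integral over $(0)$ is $O(T^{-1/6})$. Hence
\[
|\zeta(\sigma+it)|^2=\sum_{m,n}\frac{(m/n)^{-it}}{\sqrt{mn}}U(mn)+O(T^{-1/6}),\qquad
U(y)=\frac{Q^{-\alpha}}{2\pi i}\int_{(1)}\Big(\frac Qy\Big)^z\Phi(z)\,dz.
\]
Moving this line to $(-1)$ or far to the right, we see that $|U(y)|+y|U'(y)|\ll_K(1+y/Q)^{-K}$ for $y\ge1$ and every $K$.

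Now multiply by $(a/b)^{-it}$ and average. The terms with $am=bn$ give
\[
\frac{Q^{-\alpha}}{2\pi i}\int_{(1)}\frac{Q^z\zeta(1+2z)}{(ab)^{1/2+z}}\Phi(z)\,dz.
\]
There is no pole at $0$, since $\Phi(0)=0$. Moving the line to $(-1)$ yields the right side of (\ref{eq:second}) with error $O(\sqrt{ab}/T)$.

It remains to bound the terms with $d=am-bn\ne0$, namely
\[
\sum\frac{U(mn)}{\sqrt{mn}}\,\widehat\varphi\Big(H\log\Big(1+\frac d{bn}\Big)\Big)\exp\Big(-iT_0\log\Big(1+\frac d{bn}\Big)\Big).
\]
Write $\lesssim$ for an inequality up to a factor $T^{O(\eps)}$, with an absolute constant in the exponent. We may discard the terms with $mn>T^{1+\eps}$ or $|d|>bnT^\eps/H$. Split the rest into dyadic ranges $n\asymp R$, where $H\lesssim R\lesssim T^{1/2}$ and $|d|\lesssim R/H$.

For fixed $d$, we have $n=a(u+u_0)$, where $u_0\in[0,1)$ is fixed and the integer $u$ runs over an interval. Since $d/(bn)=o(1)$ and $u\to\infty$, the derivatives of the phase are asymptotic to those of $-T_0d/(abu)$. The amplitude has supremum and total variation $\lesssim1/R$. By (\ref{eq:pair}) and partial summation, one dyadic range contributes
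\[
\lesssim\frac RH\cdot\frac1R\Big(\Big(\frac T{HR}\Big)^{76/207}R^{110/207}+1\Big)\lesssim T^{93/207}H^{-283/207}.
\]
As $\theta>93/283$, the total is $O(T^{-5\eps})$ when $\eps$ is small enough. $\square$

\medskip
Fix a smooth function $\psi:\mathbb R\to[0,1]$ which equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. With $y=T^\eps$, define the mollifier
\[
\M(s)=\sum_n\frac{\mu(n)}{n^s}\,\psi\Big(\frac{\log n}{\log y}\Big).
\]

\begin{lemma}\label{mollified}
Let $\sigma=\frac12+\alpha$ with $2/\log y\le\alpha\le3/4$, and let $|h|\le T/6$. For every window $\I$,
\[
\E_\I\big|(\zeta\M)(\sigma+it+ih)-1\big|^2|A_{j,w}(t)|^2\ll T^{-\eps\alpha/2}q_j\,\omega(w).
\]
\end{lemma}

\textbf{Proof:} Let $\M_X(s)$ be $\M(s)$ with $X_n$ inserted in its $n$-th term. Apply Lemma \ref{twisted} on $\I+h$, with $A_2=A_{j,w}^{[-h]}$ and $A_1=\M_X(\sigma)A_2$. The error term is $O(T^{-\eps}\E|A_{j,w}|^2)$, which is acceptable by Lemma \ref{local}.

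For the main term, put $\Psi(z)=-\int\psi'(u)e^{-uz}du$ and $a=\frac12\alpha\log y\ge1$. Then $\Psi(a+i\tau)\ll_Ke^{-a/2}(1+|\tau|)^{-K}$ for every $K$, and $1-\psi(u)=\frac1{2\pi i}\int_{(a)}e^{uz}\Psi(z)\,dz/z$. Comparing the coefficients of $X_n$, we obtain the identity in $L^2$
\[
1-\zeta_X(\sigma)\M_X(\sigma)=\frac1{2\pi i}\int_{(a)}\frac{\zeta_X(\sigma)}{\zeta_X(\sigma-z/\log y)}\,\Psi(z)\frac{dz}z.
\]
At $z=a+i\tau$, the squared modulus of the quotient is a weight, with
\[
u_p=2\log\bigg|\frac{1-X_pp^{-\sigma+z/\log y}}{1-X_pp^{-\sigma}}\bigg|,\qquad
\eta_p\ll p^{-\alpha/2}\min\big(1,\ \alpha(1+|\tau|)\log p\big).
\]
Splitting the primes at $\log p=1/(\alpha(1+|\tau|))$ and at $\log p=1/\alpha$, we find that its size is $O(\log(2+|\tau|))$. This remains true after the substitution $X_p\mapsto X_pp^{-ih}$, which preserves $\E$. By Minkowski's inequality and Lemma \ref{local}, the main term is
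\[
\ll q_j\,\omega(w)\Big(\int|\Psi(a+i\tau)|(2+|\tau|)^Cd\tau\Big)^2\ll e^{-a}q_j\,\omega(w).
\]
Finally, $e^{-a}=T^{-\eps\alpha/2}$. $\square$

\medskip
\textbf{Proof of Proposition \ref{density}:} Let $x=x_{j-1}$, so that $1/\log x=3r_{j-1}/\log T$. For large $j_0$ we have $x^6\le T^{\eps/4}$. At a zero satisfying (\ref{eq:Z}), with $j-1$ in place of $j$, the subharmonic function $|\zeta\M-1|^2$ equals $1$. So its mean over the disc of radius $\delta/2$ about that zero is at least $1$. A point $\frac12+\alpha+i(t+h)$ of this disc satisfies $\delta/2\le\alpha\le3\delta/2$ and $|h|\le2x^{6\alpha}/\log x$. Therefore
\[
\one_{\mathcal Z_{j-1}}(t)\ll\int_{1/\log x}^{3/4}\int_{|h|\le2x^{6\alpha}/\log x}\big|(\zeta\M)(\tfrac12+\alpha+it+ih)-1\big|^2\,dh\,\frac{d\alpha}{\alpha^2}.
\]
By Lemma \ref{mollified}, the expectation in the proposition is
\[
\ll q_j\,\omega(w)\int_{1/\log x}^\infty\frac{T^{-\eps\alpha/4}}{\alpha^2\log x}\,d\alpha\le q_j\,\omega(w)\,e^{-3\eps r_{j-1}/4}.
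\]
It remains to note that $3r_{j-1}>r_j$. $\square$

\section{An Application of Selberg's Approximation Formula}\label{s:selberg}

We use Theorem 2 of \cite{S46}. It states that for $t\ge2$ and $2\le x\le t^2$,
\[
S(t)=\frac1\pi\Im\sum_{1<n<x^3}\frac{\Lambda_x(n)}{n^{\sigma_{x,t}+it}\log n}
+O\bigg(\Big(\sigma_{x,t}-\frac12\Big)\Big(\Big|\sum_{n<x^3}\frac{\Lambda_x(n)}{n^{\sigma_{x,t}+it}}\Big|+\log t\Big)\bigg).
\]
The coefficients do not depend on $t$. They satisfy $0\le\Lambda_x(n)\le\Lambda(n)$, and $\Lambda_x(n)=\Lambda(n)$ for $n\le x$. Further, $\sigma_{x,t}=\frac12+2\max(\delta,2/\log x)$, where the maximum is over the zeros $\frac12+\delta+i\gamma$ with $|t-\gamma|\le x^{3|\delta|}/\log x$.

Take $x=x_j$ with $j_0\le j<J$, and let $t\in[T/2,2T]\setminus\mathcal Z_j$. Then $\sigma_{x,t}=\frac12+4/\log x$. Cubes and higher powers of primes contribute $O(1)$ to the first sum. Squares and higher powers contribute $O(\log x)$ to the second. Also,
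\[
1-\frac{\Lambda_x(p)}{\log p}\,p^{-4/\log x}\ll\frac{\log p}{\log x}.
\]
Subtracting $S_j$, and separating the real and imaginary parts of the second sum, we obtain
\begin{equation}\label{eq:SQ}
|S(t)-S_j|\ll r_j+|Q_{j,1}|+|Q_{j,2}|+|Q_{j,3}|.
\end{equation}
Here each $Q_{j,a}$ is a fixed polynomial of the form
\[
\Re\sum_{p\le y_j}(c_pX_p+c_p'X_p^2),\qquad c_p\ll\frac{\log p}{\sqrt p\,\log y_j},\quad c_p'\ll\frac1p.
\]
It has length at most $y_j^2$, and $\exp(\pm Q_{j,a})$ are weights of size $O(1)$.

For $j_0\le j<J$, define the exceptional set
\[
\mathcal E_j=\mathcal Z_j\cup\{|P_j|>b_j\}\cup\bigcup_{a=1}^3\{|Q_{j,a}|>r_j\},
\]
and let $\mathcal E_{j_0-1}$ be the whole line.

\begin{lemma}\label{bad}
For every window $\I$, for $j_0\le j\le J$ and for real $w$,
\[
\E_\I\,\one_{\mathcal E_{j-1}}|A_{j,w}|^2\ll e^{-\eps r_j/4}q_j\,\omega(w).
\]
\end{lemma}

\textbf{Proof:} For $j=j_0$ this follows from (\ref{eq:mean}) and Lemma \ref{local}, since $j_0$ is a constant. Let $j>j_0$. The set $\mathcal Z_{j-1}$ is covered by Proposition \ref{density}. Put $m=\lfloor\eps r_{j-1}\rfloor$, and bound the indicators of the other sets by $(P_{j-1}/b_{j-1})^{2m}$ and $(Q/r_{j-1})^{2m}$, where $Q=Q_{j-1,a}$. The polynomials $P_{j-1}^mA_{j,w}$ and $Q^mA_{j,w}$ have length at most $T^{3\eps}$. So by (\ref{eq:mean}) we may replace $\E_\I$ by $\E$, at the cost of a bounded factor.

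For large $j_0$ we have $(Cm/b_{j-1}^2)^m\le e^{-m}$. Also,
\[
(Q/r_{j-1})^{2m}\le(2m)!\,r_{j-1}^{-2m}\cosh Q\le e^{-m}\cosh Q.
\]
By Lemma \ref{local}, each of these sets contributes $O(e^{-m}q_j\omega(w))$. Since $m\ge\eps r_j/e-1$, this suffices. $\square$

\medskip
\textbf{Proof of Proposition \ref{propA}:} Given $t\in\I$, let $j$ be the largest integer in $[j_0,J]$ with $t\in\mathcal E_{j-1}$. Then $|P_l|\le b_l$ for $j\le l<J$, so Lemma \ref{pointwise} applies. Moreover $|S(t)-S_j|\le C_1r_j$, with an absolute constant $C_1\ge1$. For $j<J$ this follows from (\ref{eq:SQ}), and for $j=J$ from $S(t)=O(\log T)$.

We now choose $\lambda_0=\eps/(16C_1)$. Then
\[
\big|\one\{S(t)>v\}-\one\{S_j>v\}\big|\le\one\{|S_j-v|\le C_1r_j\}\le e^{\eps r_j/8}e^{-2\lambda_0|S_j-v|}.
\]
Since $q_j,\Omega_j\ge1$, the two parts of Lemma \ref{pointwise} give, for $a\in\{1,2\}$,
\begin{align*}
\big|\A_v-\one\{S(t)>v\}\big|^a&\ll e^{\eps r_j/8}q_j\,\Omega_j\,e^{-2\lambda_0|S_j-v|}\\
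&\ll e^{\eps r_j/8}q_j\,\one_{\mathcal E_{j-1}}(t)\sum_{n\in\mathbb Z}e^{-2\lambda_0|n|}\,|A_{j,v+n}|^2.
\end{align*}
Summing the last expression over all $j$, we get a bound that is valid for every $t\in\I$. By Lemma \ref{bad} and (\ref{eq:omega}), its mean is
\[
\ll\sum_{j\ge j_0}e^{-\eps r_j/8}q_j^2\sum_{n\in\mathbb Z}e^{-\lambda_0|n|}\,\omega(v)\ll\omega(v).\qquad\square
\]

The proofs of Theorems \ref{thmS} and \ref{main} are now complete.

\section{Covariance}\label{s:cov}

Mertens' estimates give $2\pi^2\Gamma(h)=\log|\zeta(1+1/\log T+ih)|+O(1)$, uniformly in $h$. The function $\zeta$ has a simple pole at $1$ and no zeros with real part at least $1$. Also, $\zeta(\sigma+ih)^{\pm1}\ll\log^7(2+|h|)$ for $\sigma\ge1$ and $|h|\ge1$ \cite[Chapter III]{Tit}. Hence
\begin{equation}\label{eq:cov}
\Gamma(h)=\begin{cases}V-\dfrac1{2\pi^2}\log(1+|h|\log T)+O(1),&|h|\le10,\\[2mm]O(\log\log(3+|h|)),&|h|\ge1.\end{cases}
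\end{equation}
If $(G_1,G_2)$ has variances $V$ and covariance $V-\kappa$, we write $G_\pm=(G_2\pm G_1)/2$. The variables $G_+$ and $G_-$ are independent, with variances $V-\kappa/2$ and $\kappa/2$.

\medskip
\textbf{Proof of Theorem \ref{main2}:} Put $V=L/2\pi^2$ and $v_a=\xi_a\sqrt V$, and work in one run of indices. Apply (\ref{eq:sandwich}) to both $f_k$ and $f_{k+d}$. The two points at which $S$ is evaluated differ by
\[
h=(d+v_2-v_1)/\nu.
\]
By Theorem \ref{thmS}, the required probability is $\PP\{G_1>v_1,G_2>v_2\}+O(\omega(v_1)+\omega(v_2))$, for any choice of covariance $\Gamma(h)+O(1)$. It remains to replace this covariance by $(1-\beta)_+V$. Let $u=|v_2-v_1|\ll L$.

Suppose first that $\beta>1$. Then $h\ge1$, and by (\ref{eq:cov}) the correlation is $O_B(\log L/L)$. The derivative of a Gaussian quadrant probability with respect to the correlation is the standardized joint density at the corner. This density is $O(e^{-\xi_1^2/2})$, so the correlation may be replaced by $0$.

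If $\beta\le1$ and $u\le d/2$, then (\ref{eq:cov}) gives $\Gamma(h)=(1-\beta)V+O(1)$, and there is nothing more to prove.

Finally, let $\beta\le1$ and $u>d/2$. Both covariances can then be taken in the form $V-\kappa$, with $0\le\kappa\ll\log(2+u)=o(V)$. It suffices to show that for every such $\kappa$ the quadrant probability is $\PP\{G_1>\max(v_1,v_2)\}+O(\omega(v_1)+\omega(v_2))$. By symmetry, assume that $v_2=v_1+u$. The event $\{G_1\le v_1,\ G_2>v_2\}$ implies that $G_->u/2$ and $|G_+-v_1|\le G_-$. The density of $G_+$ is $O(\omega)$. So this event has probability
\[
\ll\omega(v_1)\,\E\big[G_-e^{G_-}\one\{G_->u/2\}\big]\le\omega(v_1)\,e^{-u/2}\,\E e^{3G_-}=\omega(v_1)\,e^{9\kappa/4-u/2}\ll\omega(v_1).\qquad\square
\]

\section{Gram's Law and Sign Changes}\label{s:sign}

\begin{lemma}\label{cross}
There are constants $C_2,c_2>0$ with the following property. If $h=C_2/\log T$, if $\I$ and $\I+h$ are windows, and if $|a|\le c_2V$, then
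\[
\PP_\I\{S(t)<a<S(t+h)\}\ge\omega(a).
\]
\end{lemma}

\textbf{Proof:} Let $\kappa\ge1$ be a constant, and put $C_2=e^{2\pi^2\kappa}$ and $c_2=\min(\lambda_0,\kappa^{-1/2})$. For large $T$, (\ref{eq:cov}) gives $\Gamma(h)=V-\kappa+O(1)$ with an absolute implied constant. Apply Theorem \ref{thmS} with covariance $V-\kappa$. The probability in the lemma is then
\[
\PP\{G_1<a<G_2\}+O(\omega(a)),
\]
where the implied constant does not depend on $\kappa$.

The Gaussian event contains $\{G_->\sqrt\kappa,\ |G_+-a|<\sqrt\kappa\}$, and $\PP\{G_->\sqrt\kappa\}$ is an absolute constant. For $|u|<\sqrt\kappa$ and large $T$, the condition $|a|\le V/\sqrt\kappa$ gives
\[
\frac{(a+u)^2}{2V-\kappa}=\frac{a^2}{2V}+O(1).
\]
Hence $\PP\{G_1<a<G_2\}\gg\sqrt\kappa\,\omega(a)$, again with an absolute constant. Now take $\kappa$ large. $\square$

\begin{lemma}\label{jump}
Let $t<t'$ be large and not ordinates, and suppose that $S(t)<-v<S(t')$. Then there is an index $k$ with $t<\gamma_k<t'$ and $v-1<D_k\le v$.
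\end{lemma}

\textbf{Proof:} Let $n=\mathcal N(t')$. Since $g$ is increasing, $n>\mathcal N(t)$. So $t<\gamma_n<t'$ and $D_n<g(t')-n=-S(t')<v$. Let $k\le n$ be the least index with $\gamma_k>t$ and $D_k\le v$. If $\gamma_{k-1}>t$, then $D_k\ge D_{k-1}-1>v-1$. Otherwise $\mathcal N(t)=k-1$, and $D_k>g(t)-k=-S(t)-1>v-1$. $\square$

\medskip
\textbf{Proof of Theorem \ref{main3}:} We decrease $c$ if necessary. The upper bound in (i) follows from (\ref{eq:Df}) and Theorem \ref{main}(i).

For the lower bound, take a run of indices and its window $\I$, as in Section \ref{s:outline}. By Lemma \ref{cross}, the set of $t\in\I$ with $S(t)<-v<S(t+h)$ has measure at least $H\omega(v)$. It therefore contains $\gg H\omega(v)/h\gg H\omega(v)\log T$ points $t$ for which the intervals $[t,t+h]$ are disjoint and have no ordinate as an endpoint. By Lemma \ref{jump}, each interval contains some $\gamma_k$ with $v-1<D_k\le v$. All but $O(\log T)$ of these indices belong to the run, and the run has $\asymp H\log T$ elements. Since $\omega(v)\asymp L^{-1/2}e^{-\pi^2v^2/L}$, part (i) follows.

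For (ii), cut $[T,T+H]$ into windows and take $v=0$. Each of the disjoint intervals just constructed contains a sign change, and this gives the lower bound. Conversely, changes from $-$ to $+$ alternate with changes from $+$ to $-$. By Lemma \ref{jump}, distinct changes from $-$ to $+$ give distinct indices $k$ with $\gamma_k\in[T,T+H]$ and $-1<D_k\le0$. The zeros in $[T,T+H]$ have $\asymp H\log T$ consecutive indices, to which (i) applies with a slightly smaller exponent. This gives the upper bound. $\square$

\section{Conclusion}\label{s:concl}

For displacements of $o(\log\log N)$ mean spacings, the Gaussian law gives the asymptotic probability of every interval that covers a growing number of spacings. It gives the correct order of magnitude for a single spacing.

We have not obtained an asymptotic formula for a single spacing, and so the constant in Selberg's conjecture on sign changes remains open. The obstacle is the bounded remainder in Selberg's approximation formula, whose size we control but whose distribution we do not. For the same reason, we do not know whether the error term in (\ref{eq:main}) can be reduced for $f_k$ itself. It would also be of interest to carry the argument over to $\log|\zeta(\frac12+it)|$, where the singularities at the zeros need separate treatment.

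\end{document}
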